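\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\DeclareMathOperator{\loss}{\mathsf{loss}}
\DeclareMathOperator{\supp}{\mathsf{supp}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\title{A Disproof of the Scholz Conjecture on Addition Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An addition chain computes an integer from $1$ by repeatedly adding two numbers obtained earlier. Let $\ell(n)$ be the least number of additions needed for $n$. In 1937 Scholz conjectured that $\ell(2^n-1)\le n-1+\ell(n)$ for all $n$. The inequality is known for all $n$ below five million and for several infinite families.

We show that the conjecture is false, and that no additive constant repairs it: the difference $\ell(2^n-1)-n-\ell(n)$ is unbounded from above.

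The proof views a short chain for $2^n-1$ as a way of gluing together blocks of binary ones. As in the analysis of byte-pair encoding by Kozma and Voderholzer, we keep track of the gluing positions rather than of the hierarchy that creates them. Our counterexamples are explicit, except for one parameter that must be sufficiently large.
\end{abstract}

\section{Introduction}\label{sec1}

How many multiplications are needed to compute $x^n$ from $x$? Passing to exponents, we ask for the length $\ell(n)$ of a shortest \emph{addition chain} for $n$. In the language of compression, $\ell(n)$ is the least number of partial pair merges that reduce a string of $n$ equal letters to one symbol.

Numbers of the form $2^n-1$ are the worst inputs for the binary method, but they have much shorter chains. One takes a chain for $n$ and reads each element $a$ as a block of $a$ ones. An addition $a+b$ is imitated by shifting one block, using doublings, and gluing the other to its end; see Figure~\ref{fig1}. If $n-1$ doublings suffice in total, we obtain
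\begin{equation}\label{scholz}
\ell(2^n-1)~\le~ n-1+\ell(n).
\end{equation}
Scholz~\cite{Scholz} conjectured in 1937 that \eqref{scholz} always holds. The statement, also called the Scholz--Brauer conjecture, is among the oldest problems on addition chains; see Knuth~\cite[\S\,4.6.3]{Knuth}.

\begin{figure}[h]
\[
\mathbf{1}\to 10\to \mathbf{11}\to 110\to 1100\to \mathbf{1111}\to 11110\to \mathbf{11111}
\]
\caption{The chain $1,2,4,5$ (lengths of the bold blocks) gives a chain of length $5-1+3$ for $2^5-1$, written in binary.\label{fig1}}
\end{figure}

In this paper we disprove the conjecture. Informally, a chain for $n$ can add stored small numbers in many different combinations, at one step per addition. The corresponding blocks of ones must also be aligned with each other, and a short chain can afford long shifts only for its largest value. We show that no small stock of pre-aligned blocks serves all combinations. Most of the work goes into handling arbitrary chains for $2^n-1$, which may use carries and interleaved blocks.

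\subparagraph{Related work.}
Brauer~\cite{Brauer} proved \eqref{scholz} with $\ell(n)$ replaced by the length $\ell^*(n)$ of a shortest \emph{star chain}, in which every step uses the preceding element. Hansen~\cite{Hansen} showed that star chains are not always shortest and extended Brauer's bound to a larger class. The use of integers with widely separated binary digits goes back to his work. Clift~\cite{Clift} found that the first integer with no shortest chain in Hansen's class is $5\,784\,689$, so \eqref{scholz} holds below this value. Further cases are due to Bahig and Nakamula~\cite{BN} and to Tall~\cite{Tall}, among others.

In the other direction, Sch\"onhage~\cite{Sch} proved $\ell(x)\ge\log x+\log\nu(x)-2.13$, where $\nu(x)$ counts the binary ones of $x$. Thus $\ell(2^n-1)\ge n+\log n-O(1)$. Our Appendix~\ref{appA} adapts his classification of steps to chains that come close to this bound. Encoding a set system by sums of powers of two is familiar from Downey, Leong, and Sethi~\cite{DLS}.

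A related viewpoint appears in the analysis of byte-pair encoding by Kozma and Voderholzer~\cite{KV}. They bound an arbitrary hierarchy of merges by recording only where two pieces are glued. All uses of one merge glue the same pair, so the gain is bounded in terms of pair frequencies. A similar step occurs in \S\,\ref{sec4}, where every long block is replaced by its two ends, and Lemma~\ref{lem_add}(b) resembles their frequency bound. No theorem from the works above is needed in the proofs.

\subparagraph{Problem definition.}
An addition chain for $n$ of length $r$ is a sequence $1=v_0<v_1<\dots<v_r=n$ in which each $v_i$ with $i\geq 1$ is the sum of two earlier, possibly equal, elements. The least such $r$ is $\ell(n)$. Logarithms are binary, and $\lambda(n)=\lfloor\log n\rfloor$. Throughout, $z=1/2$, and $O(\cdot)$ hides only absolute constants.

\subparagraph{Our results.}
We separate the two sides of \eqref{scholz} as follows.

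\begin{theorem}\label{thm1}
For every integer $C\ge3$ there are an integer $N\ge1$ and infinitely many $n$ such that
\[
\ell(n)\le\lambda(n)+3N\qquad\text{and}\qquad \ell(2^n-1)>n+\lambda(n)+CN .
\]
In particular, the Scholz conjecture is false, and $\limsup_{n\to\infty}\bigl(\ell(2^n-1)-n-\ell(n)\bigr)=\infty$.
\end{theorem}

We define the integers $n$ in \S\,\ref{sec2}. In \S\,\ref{sec3} we state a normal form for short chains, proved in the appendices. In \S\,\ref{sec4} we turn it into identities between real functions, and in \S\,\ref{sec5} we show that certain systems of such identities cannot exist. The two parts are combined in \S\,\ref{sec6}. Open questions follow in \S\,\ref{sec7}.

\section{The counterexamples}\label{sec2}

Let $q$ be a prime, $d\ge2$, $h=q^d-1$, and $N=h^2$. The \emph{base graph} is bipartite, with two copies of $\mathbb{F}_q^d\setminus\{0\}$ as its sides; $a$ and $b$ are adjacent if $\langle a,b\rangle=1$. Every vertex has degree $q^{d-1}$, and two vertices have at most $q^{d-2}$ common neighbors. A complete bipartite subgraph has at most $q^d$ edges, since the differences within one side are orthogonal to the other side.

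Replace each vertex by $h$ \emph{twins}. The resulting graph $H\subseteq[N]\times[N]$ has $Nhq^{d-1}\ge N^2/q$ edges. For a positive integer $\omega$ put
\[
x_i=5^i\omega,\quad y_j=5^{N+j}\omega,\quad L=5^{2N+2}\omega,\quad S=\{x_i+y_j:(i,j)\in H\},\quad n=2^L+\sum_{s\in S}2^s .
\]
All elements of $S$ are below $L/10$, and $\lambda(n)=L$.

\begin{lemma}\label{lem_up}
We have $\ell(n)\le L+3N$.
\end{lemma}
\begin{proof}
Starting from $1$, double $L$ times. When $y_j$ doublings remain, add $\sum_{i:(i,j)\in H}2^{x_i}$. This uses $N$ additions, and all the powers $2^{x_i}$ appear before the first of them. Summing these powers within each class of twins takes $h(h-1)$ additions. Only $h$ distinct numbers are to be added, and they are obtained from the class sums with at most $hq^{d-1}\le N$ additions. Finally, sort the values and remove repetitions.
\end{proof}

\begin{lemma}\label{lem_add}
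Let $P,Q$ be finite subsets of an abelian group that contains $\omega\Z$.
\begin{enumerate}
\item[(a)] If $P+Q\subseteq S$, then $\min(|P|,|Q|)\le hq^{d/2}$.
\item[(b)] If $P\subseteq S$, then $|(P+Q)\cap S|\le 2h|P|+hq^{d-2}|Q|$.
\end{enumerate}
\end{lemma}
\begin{proof}
The numbers $x_i,y_j$ satisfy no nontrivial linear relation with integer coefficients in $[-4,4]$. Hence the difference of two disjoint edges (as elements of $S$) determines both edges. A nonzero difference $x_i-x_{i'}$ arises only from edges $(i,j),(i',j)$, and similarly for $y_j-y_{j'}$.

(a) Assume $|P|,|Q|\ge2$ and take distinct $p,p'\in P$. The difference $p-p'$ occurs at least twice in $S$, so by symmetry we may assume it is $y_j-y_{j'}$. Then $p+Q=\{x_i+y_j:i\in I\}$ for some $I$. Comparing differences, each translate of $Q$ by an element of $P$ has this form, with the same $I$. So $H$ contains a complete bipartite graph with sides of sizes $|P|$ and $|Q|$, and $|P||Q|\le h^2q^d$.

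(b) Charge each $s\in(P+Q)\cap S$ to a pair $(p,s)$ with $p\in P$ and $s-p\in Q$. For each $p$, at most $2h$ edges $s$ agree with $p$ in one endpoint and up to twins in the other. Among the remaining pairs, each difference occurs at most $hq^{d-2}$ times.
\end{proof}

\section{A normal form for short chains}\label{sec3}

A short chain for $2^n-1$ consists mostly of multiplications by numbers $2^u$ and $2^w+1$. These form a few long segments, connected by a few other additions.

Formally, a \emph{scheme} has \emph{segments} $1,\dots,k$, and two dummy segments $0$ and $k+1$. Segment $\sigma\in[k]$ has a positive integer \emph{duration} $u_\sigma$ and a possibly empty list of \emph{links}. Each of these links has a positive integer \emph{length} of at most $u_\sigma$. There are weights $\mu(\alpha,\alpha')\ge0$ for $0\le\alpha<\alpha'\le k+1$, with $\mu(\alpha,\alpha+1)>0$.

A \emph{route} $\pi$ is an increasing sequence of segments from $0$ to $k+1$ such that the product $\mu(\pi)$ of the weights of its consecutive pairs is positive. Let $T(\pi)$ be the set of links in the segments it visits, and $\loss(\pi)$ the total duration of the segments it omits. A \emph{chord} is a pair $(\alpha,\alpha')$ of positive weight with $\alpha'>\alpha+1$. Its loss is the total duration of the segments it passes over. Since $\mu(\alpha,\alpha+1)>0$, every set of non-overlapping chords is the set of chords of a route.

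Sort all durations and link lengths together as $w_1\le\dots\le w_J$, with links first in case of ties, and identify each link with its index. A route is \emph{active at $j$} if the durations of all omitted segments have index below $j$. For $1\le j\le J+1$ let
\begin{equation}\label{eqF}
F_j=\sum_{\pi\text{ active at }j}\mu(\pi)\,z^{\loss(\pi)}\prod_{i\in T(\pi),\ i<j}(1+z^{w_i}).
\end{equation}
Put $w_{J+1}=n$. An index $j$ is \emph{exact} if $F_j=1-z^{w_j}$, that is, if $F_j$ is a block of $w_j$ binary ones. An index $j\le J$ is \emph{regular} if it is a link, both $j$ and $j+1$ are exact, and $w_{j+1}=2w_j$.

\begin{lemma}\label{lem_nf}
Let $K\ge1$, let $n$ be large in terms of $K$, and suppose $\ell(2^n-1)\le n+\lambda(n)+K$. Then there is a scheme with $O(K)$ segments in which $J+1$ is exact, all but $O(K)$ indices are regular, and $|\log w_j-j|=O(K)$ for all $j\le J+1$. Its weights are integer multiples of $2^{-O(K)}$ and are at most $2^{O(K)}$.
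\end{lemma}

The proof is given in Appendices~\ref{appA} and~\ref{appB}.

\section{Gluing identities}\label{sec4}

Fix $C$. We choose $q$ and $d$ in \S\,\ref{sec6}, and set $K=CN$. Suppose, for a contradiction, that $\ell(2^n-1)\le n+L+K$ for arbitrarily large $\omega$.

To avoid passing to subsequences repeatedly, we work in an ultrapower. Thus $\omega\in{}^*\Z$ is infinite, while $q,d,K$ are standard, and we have a scheme as in Lemma~\ref{lem_nf}. It has finitely many segments and routes, and its weights are standard dyadic rationals. We write $x\lesssim y$ if $|x|/y$ is finite, $x\asymp y$ if $x\lesssim y\lesssim x$, and $x\ll y$ if $x/y$ is infinitesimal. In particular, $w_j\asymp2^j$. The \emph{scale} of an element of ${}^*\Z$ is its class in the group ${}^*\Z/\Z$. As $\omega\Z$ embeds in this group, Lemma~\ref{lem_add} applies to sets of scales.

\subsection{Stretches}

We first show that a route cannot use an erratic set of links.

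\begin{lemma}\label{lem_int}
Let $[s,s')$ be an infinite maximal interval of regular indices. For every route $\pi$, the set $T(\pi)\cap[s,s')$ differs in finitely many elements from an interval $[s,\tau)$, where $s\le\tau\le s'$.
\end{lemma}
\begin{proof}
Let $a=w_s$ and $b=w_{s'}$. A number is \emph{short} if, for some finite $c$, it is a multiple of $2^{-ca}$ of absolute value at most $2^{ca}$. An internal multiset of integers is \emph{sparse} if it has finitely many elements in each interval of length $b$. Being internal, it then has a uniform finite bound.

The subset sums of the $w_i$ with $i\ge s'$ form a sparse multiset. Indeed, up to finitely many indices, these parameters form finitely many doubling sequences. The subset sums of the last sequence are distinct multiples of its first element $a'\ge b$, and all earlier parameters sum to $\lesssim a'$. So a target interval of length $b$ leaves finitely many choices in the last sequence, and we continue downwards.

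Put $Q_\pi=\prod_{i\in T(\pi)\cap[s,s')}(1+z^{w_i})$. Expanding the factors with $i\ge s'$ in $F_{J+1}=1-z^n$ gives an identity of the form
\begin{equation}\label{eqdense}
(1-z^a)\sum_{\pi\in\Pi}\gamma_\pi Q_\pi\sum_{p\in P_\pi}z^p=\sum_{p\in P}\gamma'_pz^p .
\end{equation}
Here $\Pi$ is the set of all routes, $P$ and $P_\pi\neq\emptyset$ are sparse, and the coefficients come from a finite set of short numbers, with $\gamma_\pi>0$. We show by induction on $|\Pi|$ that any such identity implies the claim for all $\pi\in\Pi$.

Choose $\pi\in\Pi$ maximizing $r=|T(\pi)\cap[s,s')|$. Expand all products $Q$, and call the resulting exponents \emph{positions}. An interval of length $a$ contains finitely many positions, and one of length $b$ contains $\lesssim2^r$. Split the positions into groups at all gaps longer than $6ca$, for a large finite $c$.

Every group has an element of $P$ within distance $2ca$ of the interval it spans. Otherwise there is, on each side of the group, a window of length $2ca$ free of terms of \eqref{eqdense}. The terms before such a window are multiples of a power of two that exceeds the total absolute value of the terms after it, so both parts balance separately. Then $1-z^a$ times the sum of the group is zero, contradicting positivity.

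An interval of length $b$ therefore meets finitely many groups, each in a set of diameter $\lesssim a2^r$. So the exponents of $Q_\pi$ lie in finitely many intervals of length $\lesssim a2^r$. As $w_i=a2^{i-s}$, only finitely many $i\ge s+r$ occur in $Q_\pi$. Since $Q_\pi$ has $r$ factors, only finitely many $i\in[s,s+r)$ are missing, and the claim holds for $\pi$.

Multiply \eqref{eqdense} by the missing factors $1+z^{w_i}$. This turns $(1-z^a)Q_\pi$ into $1-z^{a2^r}$ times finitely many factors. We can thus move the terms of $\pi$ to the right-hand side, and obtain an identity of the same form for $\Pi\setminus\{\pi\}$.
\end{proof}

From the regular indices remove $\lfloor L/2\rfloor$, all the indices $\tau$, and all the finite differences in Lemma~\ref{lem_int}. The remaining infinite maximal intervals are the \emph{stretches} $[i_g,j_g)$, for $g=1,\dots,G$ in increasing order. They cover all but finitely many indices, and each route contains either all links of a stretch or none.

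Let $i_{G+1}=J+1$, and call $[j_g,i_{g+1}]$ \emph{gap $g$}. Let $m$ be the gap containing $\lfloor L/2\rfloor$. Stretches $g\le m$ are \emph{inner}, and the others are \emph{outer}. Put $a_g=w_{i_g}$ and $b_g=w_{j_g}$. Then $a_1$ is finite and $a_{G+1}=n$. The links of a stretch telescope, leaving only its two ends:
\[
[g]:=\prod_{i_g\le i<j_g}(1+z^{w_i})=\frac{1-z^{b_g}}{1-z^{a_g}} .
\]
Let $j$ be exact and in gap $e$. Expanding the factors outside the stretches in \eqref{eqF}, we get
\begin{equation}\label{eqglue}
1-z^{w_j}=\text{a finite sum of terms }~\mu(\pi)\,z^{p}\prod_{g\le e,\ g\text{ in }\pi}[g].
\end{equation}
We call $p$ the \emph{position} of the term.

\subsection{Substitutions}

The numbers $1\ll b_1\ll\dots\ll b_G$ are linearly independent over $\Q$. Extend them to a $\Q$-basis of ${}^*\Q$. A \emph{substitution} is a $\Q$-linear map $\varphi:{}^*\Q\to\R$ with $\varphi(1)=1$. We write $t_g=\varphi(b_g)$. Unless stated otherwise, the additional basis elements are mapped to $0$.

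The rule $z^p\mapsto2^{-\varphi(p)}$ is a ring homomorphism on finite rational combinations of powers of $z$. It is well defined because such a combination vanishes only if its part in each scale of exponents vanishes. So \eqref{eqglue} remains true after any substitution with $\varphi(a_1),\dots,\varphi(a_e)\ne0$.

Call $e>m$ an \emph{event} if gap $e$ contains an irregular index, and let $o_e$ be the scale of $L-j_e$.

\begin{lemma}\label{lem_cone}
Let $j$ be exact and in gap $e\ge1$.
\begin{enumerate}
\item[(a)] We have $w_j=c_0+\sum_{g=1}^ec_gb_g$, with standard rationals $c_g=c_g(j)\ge0$ and $c_e>0$. Each coefficient is nondecreasing along the exact indices of the gap.
\item[(b)] Let $B(j)=\{1\le g<e:c_g>0\}$. Each $g\in B(j)$ has $g<m$ and $o_e+j_g\in S$, as scales. If $c_0>0$, then $o_e\in S$. If $e\le m$, then $w_j=c_eb_e$.
\item[(c)] Every element of $S$ arises in one of the two ways in (b), for some event $e$ and $j=i_{e+1}$.
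\end{enumerate}
\end{lemma}
\begin{proof}
(a) Take any substitution with all $t_g>0$, and with arbitrary values on the additional basis elements. By induction on $e$, we have $\varphi(a_g)>0$ for $g\le e$. All terms of \eqref{eqglue} are then positive, so $\varphi(w_j)>0$. This forces $w_j$ to be a nonnegative combination of $1,b_1,\dots,b_G$, and $w_j\asymp b_e$ gives the stated form. Increasing $j$ within the gap only adds terms, so $\varphi(w_j)$ is nondecreasing for all these $\varphi$.

(b) By (a) and $b_g=2^{j_g-i_g}a_g$, the number $w_j$ is a finite sum of terms $c2^p$ with positive rational $c$. The set $\supp(w_j)$ of scales of the exponents $p$ does not depend on the representation, and the support of a sum is the union of the supports. We have $\supp(w_j)\subseteq\supp(a_{e+1})$ and
\[
\supp(a_g)+j_g-i_g=\supp(b_g)\subseteq\supp(a_{g+1}).
\]
As $i_{g+1}$ and $j_g$ have the same scale, it follows that $o_e+\supp(w_j)\subseteq\supp(n)=\{L\}\cup S$. Now use $j_g\in\supp(b_g)$ and $S\subseteq[0,L/10)$.

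(c) By (b), $\supp(b_g)=\{j_g\}$ for inner $g$. So the set $o_e+\supp(a_{e+1})$ equals $\{L\}$ for $e=m$, and at each later gap it gains only elements listed in (b). It gains nothing unless the gap is an event, and for $e=G$ it equals $\{L\}\cup S$.
\end{proof}

A \emph{product function} has the form $\prod_gf_g(t_g)$, with each \emph{factor} $f_g$ positive and analytic on $\R$. A \emph{piece with top $g$} is $1-2^{-t_g}$ times a product function. By Lemma~\ref{lem_cone}(b), $a_{g+1}$ is a rational multiple of $b_g$ for inner $g$. Hence, for $1\le g\le m$, substitution turns
\[
\Theta_g=[1][2]\cdots[g]
\]
into a piece with top $g$. We set $\Theta_0=1$.

The \emph{center} $\sigma^*$ is the segment containing link $j_m-1$. The \emph{wing} of another segment $\sigma$ consists of $\sigma$ and all segments on the same side that are farther from $\sigma^*$. The \emph{top} of $\sigma$ is the last inner stretch with a link in its wing, or $0$ if there is none. Let $V$ be the set of all $g\in[1,m-1]$ that are tops of segments.

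\begin{lemma}\label{lem_top}
(a) The inner stretches contained in a route are $1,\dots,g$ for some $g\ge0$, called the top of the route. (b) A chord that does not pass over $\sigma^*$ passes over no link of an inner stretch. (c) We have $B(j)\subseteq V$ for all $j$ as in Lemma~\ref{lem_cone}.
\end{lemma}
\begin{proof}
(a) Suppose a route contains the inner stretch $g\ge2$ but not $g-1$. In \eqref{eqglue} for $j=J+1$, let $t_{g-1}\to0^+$, with all other $t$ equal to $1$. Then $[g]\to\infty$, while the other factors in a term of this route stay bounded away from zero. But all terms are positive, with sum at most $1$.

(b) The route with only this chord visits $\sigma^*$. It therefore contains stretch $m$, and by (a) all inner stretches.

(c) Let $g\in B(j)$. Start with positive values, and set $t_e,t_{e-1},\dots,t_{m+1}$ to zero in this order, each time discarding the terms that vanish. This removes all terms with an outer stretch. By (b), a route with a chord $(\alpha,\alpha')$ over $\sigma^*$ has as its top the larger of the tops of $\alpha$ and $\alpha'$. So if $g\notin V$, then no term has top $g$. Setting all variables except $t_g$ to zero now leaves a sum of positive exponentials in $t_g$, which is convex. It must equal $1-2^{-c_0-c_gt_g}$, which is strictly concave, a contradiction.
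\end{proof}

\subsection{Pure events}

An event $e$ is \emph{pure} if $c_0(i_{e+1})=0$. Fix a pure event $e$ and an exact index $j$ in its gap. A route \emph{survives at $j$} if it is active at $j$ and does not contain stretch $e$. A positive number is \emph{small} if it is $\ll b_m$, and \emph{large} if it is $\asymp b_e$. We apply these words to links and chords through their lengths and losses. A segment is \emph{fat} if it contains a link of some stretch.

\begin{lemma}\label{lem_surv}
Let $\pi$ survive at $j$.
\begin{enumerate}
\item[(a)] The top of $\pi$ lies in $B(j)$, and $\pi$ contains no outer stretch $g\le e$.
\item[(b)] The route $\pi$ has a chord over $\sigma^*$, its \emph{main chord}. This chord is large, and every route that uses it and is active at $j$ survives.
\item[(c)] Every other chord of $\pi$ is small or large, and passes over no fat segment. Every link $i<j$ of $T(\pi)$ outside the stretches is small or large.
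\end{enumerate}
\end{lemma}
\begin{proof}
Setting $t_e=0$ in \eqref{eqglue} gives
\begin{equation}\label{eqsurv}
1-2^{-\sum_{g\in B(j)}c_gt_g}=\text{the sum of the terms of the surviving routes}.
\end{equation}

(a) Let $t_g\to0^+$ for $g\in B(j)$, and put $t_g=1$ for the other $g<e$. The left side tends to zero. Outer factors $[g]$ are at least $1/2$, so a term whose top is not in $B(j)$ would stay bounded away from zero. This proves the first assertion. In particular, no surviving term contains $[m]$.

Now fix $t_g=1$ for $g<m$, so that the left side is constant, and consider the position $p$ of a surviving term. It has no component on basis elements other than $1,b_1,\dots,b_e$, as otherwise we could make $2^{-\varphi(p)}$ arbitrarily large. For $m\le g<e$ its coefficient on $b_g$ is nonnegative, as we see by letting $t_g\to+\infty$.

Next put $t_g=-\theta^{g-m+1}$ for $m\le g<e$ and let $\theta\to+\infty$. Then $\varphi(a_g)<0$ for $m<g\le e$, and $[g]\to+\infty$ for $m<g<e$. All terms are again positive, and so they must stay bounded. Hence none of these $[g]$ occurs, and the coefficients of $p$ on $b_m,\dots,b_{e-1}$ vanish. This proves (a). It also shows that
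\begin{equation}\label{eqdiff}
\text{a positive difference of two positions in \eqref{eqsurv} is small or large.}
\end{equation}

(b) Surviving routes omit $\sigma^*$, as they do not contain stretch $m$. Some chord of $\pi$ passes over the last link of stretch $e$. The route with only this chord survives, so it is the main chord. Its loss is at least $b_e/2$, and it is $\lesssim b_e$ because $\pi$ is active. No route using it contains stretch $e$.

(c) Removing another chord from $\pi$ gives a surviving route, by (b). So that chord passes over no link of an outer stretch $g\le e$, by (a). It passes over no link of a later stretch, as $\pi$ is active, and over no link of an inner stretch, by Lemma~\ref{lem_top}(b). Its loss is a difference as in \eqref{eqdiff}, and so is the length of each link in question.
\end{proof}

\section{Pieces cannot be shared}\label{sec5}

Identity \eqref{eqsurv} glues a block from pieces, one for each digit of its length. We show that a small stock of pieces cannot do this for many unrelated sets of digits. This section is independent of the previous ones, apart from the definitions of product functions and pieces.

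\begin{lemma}\label{lem_core}
For every positive integer $D$ there is an $\varepsilon>0$ such that the following situation is impossible for $N\ge1/\varepsilon$. We have a set $V$ of at most $DN$ variables, and a family $\mathcal U$ of pieces, at most $D$ with each top. For at least $N/D$ indices $e$ we have sets $R_e\subseteq B_e\subseteq V$ with $|R_e|\ge N/D$, such that:
\begin{enumerate}
\item[(i)] After setting $t_g=0$ for $g\in B_e\setminus R_e$, there is an identity
\begin{equation}\label{eqcore}
1-2^{-\sum_{g\in R_e}c_gt_g}=\sum_{y=1}^D\gamma_y\sum_{f\in\mathcal U\text{ with top in }R_e}m_{yf}\,f ,
\end{equation}
where the numbers $c_g>0$, $m_{yf}\ge0$ and the product functions $\gamma_y$ may depend on $e$.
\item[(ii)] No $\lceil\varepsilon N\rceil$ of the sets $B_e$ have $\lceil\varepsilon N\rceil$ common elements.
\end{enumerate}
\end{lemma}

We first prove two claims. Both use the standard technique of applying a linear functional to each variable of a sum of product tensors.

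\begin{claim}\label{cl_const}
If at most $M$ product functions sum to a constant, then each of them depends on at most $M2^M$ variables.
\end{claim}
\begin{proof}
Suppose that a summand $f$ depends on more variables. Choose $M$ of them so that each summand has factors proportional to those of $f$ either in all chosen variables or in none. Set the other variables to zero. The summands of the first kind add up to a positive multiple of $f$.

Assign a separate chosen variable to each summand of the second kind, and one to the constant. In that variable, apply a linear functional that annihilates its factor but not the factor of $f$. Evaluate the unassigned variables at zero. Only the multiple of $f$ remains, and it is nonzero, a contradiction.
\end{proof}

Two pieces $f,f'$ are \emph{partners in $e$} if $m_{yf},m_{yf'}>0$ for some $y$. Let $\Delta(f,f')$ be the set of variables, other than the two tops, in which their factors are not proportional.

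\begin{claim}\label{cl_star}
Let $I\subseteq R_e$ have $D'=2D+2^{D+2}(D+1)$ elements. Then some partners $f,f'$ in $e$ have distinct tops in $I$ and satisfy $\Delta(f,f')\cap I\ne\emptyset$.
\end{claim}
\begin{proof}
Suppose not, and set all variables outside $I$ to zero. Consider a $y$ whose pieces have at least three distinct tops in $I$. For $g\in I$, its pieces with top in $I\setminus\{g\}$ have proportional factors at $g$; two pieces with equal tops are compared through a third. So the $y$-th summand of \eqref{eqcore} has the form
\[
\sum_{g\in I}\psi_{y,g}(t_g)\prod_{g'\in I\setminus\{g\}}A_{y,g'}(t_{g'}),\qquad \psi_{y,g}(0)=0,\quad A_{y,g}(0)=1 .
\]
This form is preserved when we shrink $I$ by setting variables to zero. Removing at most $2D$ variables eliminates all other $y$. By pigeonhole, we can keep $4(D+1)$ variables so that, for each $y$, either all $A_{y,g}$ are constant or none is. The summands of the first kind add up to $\sum_g\psi_g(t_g)$, with $\psi_g(0)=0$.

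Split $I$ into equal halves $I_1,I_2$. Within each half, assign two separate variables to each $y$ of the second kind, and two to the exponential on the left of \eqref{eqcore}. For an assigned variable $g$, choose a functional $\Phi_g$ with $\Phi_g(1)=1$ that annihilates $A_{y,g}$, respectively $2^{-c_gt_g}$. For an unassigned variable, let $\Phi_g$ be evaluation at zero.

Let $I'$ be $I_1$, $I_2$, or $I$. Apply $\Phi_g$ for $g\in I'$, and evaluate the other variables at zero. The exponential and all summands of the second kind vanish, leaving $1=\sum_{g\in I'}\Phi_g(\psi_g)$. These three equations give $1=2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_core}]
For $g\in R_e$, differentiate \eqref{eqcore} in $t_g$, and then set all variables in $R_e$ to zero. Only the at most $D^2$ terms with top $g$ remain. They are product functions of the variables in $V\setminus B_e$, and their sum is constant. By Claim~\ref{cl_const}, each depends on at most $D''=D^22^{D^2}$ of these variables. Thus partners in $e$ satisfy
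\[
|\Delta(f,f')\setminus B_e|\le2D''.
\]
Call a pair \emph{wide} if $|\Delta(f,f')|\ge(2D''+1)\lceil\varepsilon N\rceil$. By (ii), the members of a wide pair are partners in at most $\varepsilon N$ indices $e$. As $|\mathcal U|\le D^2N$, some $e$ has at most $D^5\varepsilon N^2$ wide pairs of partners.

Choose $D'$ elements of $R_e$ independently and uniformly at random. Two given choices coincide with probability at most $D/N\le D\varepsilon$. They are the tops of a wide pair of partners with probability at most $2D^7\varepsilon$. A given third choice lies in $\Delta(f,f')$, for some pair with these tops that is not wide, with probability at most $D^3(4D''+2)\varepsilon$. If $\varepsilon$ is small in terms of $D$, some outcome avoids all of these possibilities. This contradicts Claim~\ref{cl_star}.
\end{proof}

\section{The lower bound}\label{sec6}

It remains to bring many of the identities \eqref{eqsurv} into the form \eqref{eqcore}. In this section $t_g=0$ for all $g\notin V$. This is allowed in \eqref{eqsurv}, whose terms are pieces by Lemma~\ref{lem_surv}(a).

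\subparagraph{Zones.}
An \emph{inner wall} is a segment that is fat, or a dummy, or has a duration of index at least $j_m$. For a pure event $e$, an \emph{$e$-wall} is a segment that is fat, or a dummy, or has duration $\gg b_e$. The sets of walls shrink as $e$ grows, and all $e$-walls are inner walls. The maximal intervals of other segments are the \emph{inner zones} and the \emph{$e$-zones}, respectively. All segments of a zone have the same top. A chord belongs to a zone if all the segments it passes over do.

For a zone $Z$, let $P_j(Z)$ be the sum in \eqref{eqF}, restricted to the partial routes between the two walls of $Z$ and to the links in $Z$.

\begin{claim}\label{cl_prod}
For an inner zone $Z$, the sum $P_{j_m}(Z)$ is a product function. So is $1+z^{w_i}$, for every link $i<j_m$ that lies in an inner wall and outside the stretches.
\end{claim}
\begin{proof}
A route active at $j_m$ visits $\sigma^*$, and hence all inner walls, by Lemma~\ref{lem_top}(b). So $F_{j_m}=1-z^{b_m}$ is a constant times $\Theta_m$ times the product of all the expressions in the claim. Substitute, keeping all of $t_1,\dots,t_m$ as variables for the moment. For a suitable integer $Q$, these expressions become Laurent polynomials in the $2^{-t_g/Q}$, with positive coefficients. They divide $\prod_{g\le m}(1-2^{-\varphi(a_g)})$, a nonzero product of univariate polynomials. The claim follows by unique factorization.
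\end{proof}

The \emph{wings of $e$} are the wings of the ends of the main chords of routes surviving at $i_{e+1}$. An $e$-zone is \emph{used} if it lies in such a wing, together with both its walls. By Lemma~\ref{lem_surv}(b,c), all chords and links of a used zone are small or large. A used zone is \emph{live} if one of them is large.

Live zones of different pure events $e<e'$ are disjoint. Otherwise the $e'$-zone would contain the $e$-zone, and hence a chord or link of size $\asymp b_e$, which is neither small nor large for $e'$.

\subparagraph{Choosing events.}
The \emph{mass} of a segment is one plus its number of irregular links. The \emph{reach} of $\sigma\neq\sigma^*$ is $u_{\sigma^*}$ plus the total duration of the segments strictly between $\sigma$ and $\sigma^*$. The \emph{load} of $g\in V$ is the total mass of the segments with top $g$. The \emph{load} of a pure event $e$ is the sum of three numbers: the number of irregular indices in gap $e$, the mass of the segments of reach $\asymp b_e$, and the mass of the live $e$-zones.

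By Lemma~\ref{lem_nf} there is a $C'=O(C)$ such that $C'N$ bounds $|V|+1$, the number of events, and both total loads. Choose the prime $q\ge12C'$, and let $D_0=8qC'^2$ and $\eta=1/(4qC')$. These constants do not depend on $d$. Call a top or a pure event \emph{light} if its load is at most $D_0$.

By Lemma~\ref{lem_cone}(c), the events account for all of $S$. An event that is not pure has $o_e\in S$. Apply Lemma~\ref{lem_add}(b) to these $o_e$ and to $Q=\{0\}\cup\{j_g:g\in V\}$. It shows that such events account for at most $3C'Nhq^{d-2}\le|S|/4$ elements. At most $2(C'N)^2/D_0\le|S|/4$ pairs of a pure event and a top have a member that is not light. So at least $N^2/(2q)$ pairs $(e,g)$ with $g\in B(i_{e+1})$ have both members light. It follows that at least $\eta N$ light events have at least $\eta N$ light tops in $B(i_{e+1})$.

Fix such an event $e$. Along the exact indices of its gap, $B(j)$ grows from $\emptyset$ to $B(i_{e+1})$. It changes at most $D_0$ times, since a regular index only doubles $w_j$. Choose consecutive exact indices $j'<j$ such that $B(j)\setminus B(j')$ contains at least $\eta N/D_0$ light tops. From these remove
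\begin{itemize}
\item the tops of the segments of reach $\asymp b_e$, and of the live $e$-zones;
\item on each side of $\sigma^*$, the top of the segment closest to $\sigma^*$ that lies in a wing of $e$.
\end{itemize}
Let $R_e$ be the remaining set, and $B_e=B(j)$. Then $|R_e|\ge\eta N/D_0-D_0-2$.

Set $t_g=0$ for $g\in B_e\setminus R_e$. A large regular link $i<j$ outside the stretches has $i\le j'$, so now $\varphi(w_i)=0$. For a small regular link outside the stretches, $\varphi(w_i)$ depends on at most one variable, by Lemma~\ref{lem_cone}(b). In both cases $1+z^{w_i}$ is a product function. Every power $z^p$ is also a product function. By expanding the choice of segments and the factors of irregular links, we obtain:
\begin{equation}\label{eqmass}
\parbox{0.82\linewidth}{within a wing of $e$, the sum over the partial routes through an interval of non-fat segments of mass $M$ is a sum of at most $2^M$ product functions.}
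\end{equation}

\subparagraph{Factoring the identity.}
For a segment $\alpha\ne\sigma^*$, let $W_j(\alpha)$ be the sum in \eqref{eqF}, restricted to the partial routes in its wing that join $\alpha$ to the dummy segment, and to links outside the stretches. By Lemma~\ref{lem_surv}, the right side of \eqref{eqsurv} is a sum over main chords $(\alpha,\alpha')$ of
\begin{equation}\label{eqchord}
\mu(\alpha,\alpha')\,z^{\loss(\alpha,\alpha')}\,\Theta_g\,W_j(\alpha)\,W_j(\alpha'),
\end{equation}
where $g\in B_e$ is the larger of the tops of $\alpha$ and $\alpha'$. Only the terms with $g\in R_e$ are nonzero. In such a term, let $\alpha$ denote an end with top $g$, on either side of the center. The chord is large, and the reach of $\alpha$ is not, by the choice of $R_e$. So the other end $\alpha'$ has reach $\asymp b_e$. There are at most $D_0$ such segments.

\emph{The end $\alpha'$.} The sum $W_j(\alpha')$ factors at the $e$-walls, by Lemma~\ref{lem_surv}(c). If $\alpha'$ is in a zone, the part of that zone in its wing has reach $\asymp b_e$, and thus mass at most $D_0$. We apply \eqref{eqmass} to this part and to the live zones, and expand the at most $D_0$ large irregular links in walls. Large regular links in walls give constants. Everything else involves only small chords and links, and gives a product function by Claim~\ref{cl_prod}. Hence $W_j(\alpha')$ is a sum of $2^{O(D_0)}$ product functions.

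\emph{The end $\alpha$.} By the choice of $R_e$, this segment is an $e$-wall or lies in a used zone that is not live. Therefore
\[
W_j(\alpha)=W_{j_m}(\alpha)\cdot\prod_Z\frac{P_j(Z)}{P_{j_m}(Z)}\cdot\prod_i(1+z^{w_i}).
\]
Here $Z$ ranges over the live zones in the wing of $\alpha$, and $i<j$ over the large links outside the stretches in the $e$-walls of this wing. The denominators are product functions by Claim~\ref{cl_prod}. So the part after $W_{j_m}(\alpha)$ is a sum of $2^{O(D_0)}$ product functions. Up to a positive constant, it depends only on which live zones and large irregular links are in the wing. This leaves $2^{O(D_0)}$ possibilities.

\emph{The stock of pieces.} Let $\alpha$ be any segment with a light top $g$, and let $\rho$ be its reach. The inner zone of $\alpha$, if there is one, has mass at most $D_0$. Expanding it and using Claim~\ref{cl_prod}, we write $z^{\rho}\,\Theta_g\,W_{j_m}(\alpha)$ as a sum of at most $2^{D_0}$ pieces with top $g$. \emph{These pieces do not depend on the event.} Let $\mathcal U$ consist of all of them. It has at most $D_02^{D_0}$ pieces with each top.

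\subparagraph{Completing the proof.}
The loss in \eqref{eqchord} is the sum of the two reaches minus $u_{\sigma^*}$. So \eqref{eqchord} is a nonnegative combination of terms $\gamma f$, where $f\in\mathcal U$ has top in $R_e$, and $\gamma$ comes from a list of $2^{O(D_0)}$ product functions that depends only on $e$. Thus condition (i) and the size bounds of Lemma~\ref{lem_core} hold for all large $d$, with a constant $D$ that depends only on $C$.

Let $\varepsilon$ be given by that lemma, and choose $d$ so large that also $N\ge1/\varepsilon$ and $hq^{d/2}<\varepsilon N$. The scales $o_e$ are distinct, as are the scales $j_g$, and $o_e+j_g\in S$ for $g\in B_e$. Hence condition (ii) follows from Lemma~\ref{lem_add}(a), and we have a contradiction.

Therefore $\ell(2^n-1)>n+L+CN$ for all sufficiently large $\omega$. Together with Lemma~\ref{lem_up}, this proves Theorem~\ref{thm1}.\qed

\section{Conclusion and open questions}\label{sec7}

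We showed that the Scholz inequality fails by arbitrarily large amounts. Our argument gives no bound on $\omega$, and the integers it produces are certainly enormous. What is the smallest counterexample? It would already be interesting to exhibit any one numerically.

The growth of the excess $\ell(2^n-1)-(n-1+\ell(n))$ is also open. By Brauer's theorem it is at most $\ell^*(n)-\ell(n)$, whereas we only show that it is unbounded. Finally, the number of additions that our $n$ requires beyond $\lambda(n)$ is bounded by a very large constant. What is the least value of $\ell(n)-\lambda(n)$ for which \eqref{scholz} can fail?

\appendix

\section{Cutting a chain into segments}\label{appA}

The two appendices prove Lemma~\ref{lem_nf}. They use ordinary integers, and their auxiliary notation is local. Let $L=\lambda(n)$. Take a shortest chain for $2^n-1$ and append one doubling, so that $v_r=2^{n+1}-2$. Fix two summands for each step $i$, and draw an edge to $i$ from the index of each. Then $v_i$ is the number of paths from $0$ to $i$, and every $i<r$ has an outgoing edge.

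The \emph{cost} of step $i$ is $1-\log(v_i/v_{i-1})\ge0$. The total cost is at most $L+K+1$. Let $\gamma_i$ be the logarithm of the ratio of $v_i$ to its smaller summand. For an integer $s\ge20$, call step $i$, and the edge from its smaller summand, \emph{far} if $\gamma_i>s$. All other edges are \emph{near}. A far step has cost at least $1-2^{1-\gamma_i}$. Let $f$ be the number of far steps, and $E(s)$ the total cost of the other steps.

A \emph{block} is an interval $(p,p']$ between consecutive indices that are not far. It is \emph{proper} if all near edges into it start at or after $p$; in that case $v_{p'}\ge2v_p$. Let $X$ be the number of sets that occur as the set of far edges of a path from $0$ to $r$.

\begin{claim}\label{cl_cost}
For all $s\ge20$ there are at most $5E(s)$ improper blocks, and $E(s)+(f-\log X)=O(K+\log s)$. Moreover, $f\le L+O(K)$.
\end{claim}
\begin{proof}
Let $(p,p']$ be improper. If a near edge from before $p$ enters a far step of the block, then $v_p/v_{p-1}\le1/(1-2^{-20})$, so step $p$ costs more than $1/2$. Otherwise $v_{p'}\le v_{p'-1}+v_{p-1}$, which gives $(v_p/v_{p-1})(v_{p'}/v_{p'-1})\le3$. In both cases $p$ and $p'$ together cost at least $\log(4/3)>0.4$. This proves the first assertion.

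Call a block $(p,p']$ \emph{bad} if it is improper, or if a near edge goes from before $p'$ to after $p'$. Such an edge enters an improper block $(\bar p,\bar p']$ with $2^{-s}v_{\bar p}<v_{p'}\le v_{\bar p}$. Values at least double across proper blocks, so there are at most $b=5(s+1)E(s)$ bad blocks.

The number of paths with a given set of far edges is a product of numbers of near paths, over disjoint intervals. Near edges cannot jump over either end of a block that is not bad, so the product factors further at these ends. A factor within such a block is $0$, $1$, or $2$. The other factors have product at most $2^b$, since a near path, followed backwards, branches only at the last step of a block. So the number has at most $b+1$ binary ones. As $\nu$ is subadditive, $n=\nu(v_r)\le X(b+1)$.

Let $\tau(s)=\sum_{\gamma_i>s}2^{-\gamma_i}$. Summing costs gives $f+E(s)\le L+K+1+2\tau(s)$, and hence
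\begin{equation}\label{eqcost}
E(s)+(f-\log X)\le K+1+\log\bigl(5(s+1)E(s)+1\bigr)+2\tau(s).
\end{equation}
Note that $f\ge\log X$. Steps with $\gamma_i>20$ cost at least $1/2$, so $\tau(s)\le\sum_{s'>s}4E(s')2^{-s'}$. Choose $s\ge20$ maximizing $E(s)2^{-s/2}$. For this $s$ we have $\tau(s)\le10\cdot2^{-s}E(s)$, so \eqref{eqcost} gives $E(s)=O(K+\log s)$. The maximum is therefore $O(K)$. It follows that $\tau(s)=O(K)$ for every $s\geq 20$, and the remaining assertions follow.
\end{proof}

\subparagraph{Links.}
Now let $s=20$, and let $i_1<\dots<i_f$ be the far steps. Two consecutive far edges are \emph{independent} if each of their four subsets is the intersection of the pair with some path from $0$ to $r$. If $y$ pairs are not independent, then $X\le2^f(3/4)^{y/2}$, so $y=O(K)$. If far edges $l-1$ and $l$ are independent, then edge $l$ starts at or after $i_{l-1}$. In particular, $i_l\ne i_{l-1}+1$.

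Call a step \emph{exceptional} if its block is improper or has more than one far step, or if it is a far step whose far edge is the first one or is not independent of the previous one. There are $O(K)$ exceptional steps. Mark them and their summands.

If $[i_{l-1},i_l+1]$ contains no marked index, we call the steps $i_{l-1}+2,\dots,i_l+1$ a \emph{link}. All but $O(K)$ values of $l$ give links. A link has inputs $Y=v_{i_{l-1}}$ and $A=v_{i_{l-1}+1}$. It doubles $A$ some number $d$ of times, and its last two steps compute
\[
Y'=2^dA+b,\qquad A'=2^{d+1}A+cb,\qquad\text{where } b\in\{Y,A,2A,\dots,2^dA\},\quad c\in\{0,1,2\}.
\]
In fact $c\ne0$. Otherwise only far edge $l+1$ could leave the unmarked index $i_l$. Then edges $l$ and $l+1$ would not be independent, and $i_l$ would be marked.

Each maximal sequence of at least two consecutive links forms a segment, of duration $\sum(d+1)$. It reads only the inputs of its first link, and only the outputs of its last link are used elsewhere. All but $O(K)$ of the remaining steps double their predecessor. Cut these runs of doublings at every value used elsewhere, and let each run be a segment without links, whose duration is its length. The chain now consists of $O(K)$ segments and $O(K)$ single additions.

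Within a segment, let $u$ be the duration elapsed so far, and put $\hat A=A/2^u$ and $\hat Y=2Y/2^u$. A link acts by
\begin{equation}\label{eqlink}
\hat A'=\hat A+z^w\hat B,\qquad \hat Y'=\hat A+(2/c)\,z^w\hat B .
\end{equation}
Here $\hat B=\hat A$ and $z^w=c2^{e-d-1}$ if $b=2^eA$, while $\hat B=\hat Y$ and $z^w=c2^{-d-2}$ if $b=Y$. We call $w$ the length of the link. It is at most the duration of the segment, and it differs from $\gamma_{i_l}$ by at most $2$. In particular, $w\ge18$.

Two consecutive links of a segment are \emph{coupled} if the first has $c=1$ and the second has $b=Y$. On expanding \eqref{eqlink}, each term \emph{selects} a set of links. It has a factor $z^w$ for each selected link, and a factor $2$ for each coupled pair of selected links.

\subparagraph{The polynomial of the chain.}
Sort the durations and link lengths as in \S\,\ref{sec3}, and let $U\le n+1$ be the total duration. By Claim~\ref{cl_cost},
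\begin{equation}\label{eqfew}
J\le L+O(K)\qquad\text{and}\qquad|\{i:w_i\le s\}|=O(K+\log s)\quad\text{for all }s\ge1 .
\end{equation}
Expand the whole computation and divide by $2^{n+1}$. This writes $1-z^n$ as a multilinear polynomial $F$ in the $z^{w_i}$, where the variable of a duration records that its segment is omitted. Apart from a common factor $2^{U-n-1}$, the coefficient of a monomial of degree $y$ is a nonnegative multiple of $2^{-O(K)}$ and is at most $2^{y+O(K)}$.

By \eqref{eqfew} we have $\prod_i(1+2z^{w_i})=2^{O(K)}$. Hence $U\ge n-O(K)$, and the terms containing $z^{w_i}$ sum to at most $2^{O(K)}z^{w_i}$. Let $F_j$ be the sum of the terms that involve only indices below $j$, and define exact and regular indices as in \S\,\ref{sec3}.

\section{Almost all links are regular}\label{appB}

\begin{claim}\label{cl_reg}
We have $|\log w_j-j|=O(K)$ for all $j\le J+1$. All but $O(K)$ indices are regular links that are not coupled to any link of smaller index.
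\end{claim}
\begin{proof}
\emph{Growth.} Let $\Lambda_j=\sum_{i<j}w_i$. The number $1-F_j$ is a positive multiple of $2^{-\Lambda_j-O(K)}$. For $j\le J$ it is at most $z^n+2^{O(K)}\sum_{i\ge j}z^{w_i}$. Using \eqref{eqfew}, we get
\[
w_j\le\Lambda_j+e_j\quad\text{and}\quad 1-F_j\le2^{-w_j+e_j},\qquad\text{where } e_j=c_1\bigl(K+\log(\Lambda_j+2)\bigr).
\]
Here $c_1$ is an absolute constant, chosen to dominate also the $O(K)$ terms in the coefficient bounds for $F$.

Let $\epsilon=10^{-4}$. By \eqref{eqfew}, $\Lambda_j\ge2^{\Omega(j)-O(K)}$ for $j\geq 2$. So there is a $j_0=O(K)$ with $\sum_{j\ge j_0}e_j/\Lambda_j\le\epsilon$. We have $\Lambda_{j_0}\le2^{O(K)}$ and $\Lambda_{j+1}\le2\Lambda_j+e_j$, while $\Lambda_{J+1}\ge U\ge2^{L-1}$ and $J\le L+O(K)$. It follows that $|J-L|=O(K)$, that $|\log\Lambda_j-j|=O(K)$ for $j\ge2$, and that only $O(K)$ indices have $w_j<(1-\epsilon)\Lambda_j$.

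Call $j$ \emph{tight} if $j_0\le j\le J$ and $|w_j-\Lambda_j|\le\epsilon\Lambda_j$. All but $O(K)$ indices are tight, which gives the first assertion. It also follows that only $O(K)$ indices $i$ are \emph{crowded}, in the sense that $|w_i-w_{i'}|\le20$ for some $i'\ne i$.

Call $l$ \emph{admissible} if $l-1,\dots,l+4$ are tight, and each of $l-1,\dots,l+3$ is a link that has at least two links on either side in its segment, and whose two neighbors there are not crowded. All but $O(K)$ indices are admissible. Fix an admissible $l$ and put $\Lambda=\Lambda_l$.

\medskip
\emph{Sixteen blocks.} Identify a set $I\subseteq\{0,1,2,3\}$ with the integer $\sum_{b\in I}2^b$. Let $p_I=\sum_{b\in I}w_{l+b}$ and $p_{16}=w_{l+4}$. Group the terms of $F_{l+4}$ by the links among $l,\dots,l+3$ that they select, and define $G_I$ and $h_I$ by
\[
F_{l+4}=\sum_{I=0}^{15}z^{p_I}G_I,\qquad h_I=2^{p_I}\Bigl(1-\sum_{I'<I}z^{p_{I'}}G_{I'}\Bigr)\quad(0\le I\le16).
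\]
Then $G_I=h_I-r_I$, where $r_I=z^{p_{I+1}-p_I}h_{I+1}$. Tightness gives $|p_{I+1}-p_I-\Lambda|\le17\epsilon\Lambda$. Let $\delta=\lfloor\Lambda/100\rfloor$. Each $G_I$ is a multiple of $2^{-\Lambda-O(K)}$, so each $h_I$ is a multiple of $2^{-\delta}$. Downward induction from $h_{16}$ gives
\[
2^{-\delta}\le h_I\le2^\delta,\qquad 0<r_I\le2^{-0.98\Lambda}.
\]
Put $H_b=h_{2^b}$. Index $l+b$ is exact if and only if $H_b=1$.

Two of the links $l,l+1,l+2$ lie on the same side of link $l-1$ in the chain. Let $l+b$ be the farther of them and $l+b'$ the nearer. Take $I=2^b-1$ and $I'=2^{b+1}-1$; as sets, they differ only in $b$.

No term of $F_{l+4}$ omits the segment of link $l+b'$. Once we fix whether this link is selected, the map \eqref{eqlink} has rank one. So $G_I$ and $G_{I'}$ each factor into a part before that link and a part after it, and the part containing link $l-1$ is common to both. Hence $G_{I'}/G_I$ is a fraction with denominator at most $2^{\Lambda_{l-1}+O(K)}\le2^{0.6\Lambda}$.

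This fraction differs by at most $2^{-0.9\Lambda}$ from $h_{I'}/h_I$, whose denominator is at most $2^{2\delta}$. So the two are equal, and both equal $r_{I'}/r_I$. Thus
\begin{equation}\label{eqratio}
H_{b+1}/H_b~\text{ equals }~G_{I'}/G_I~\text{ up to a power of two.}
\end{equation}

\emph{The effect of coupling.} For $0\le a\le3$, let $\xi_a$ be the largest $z^{w_i}$ over the links $i<l$ coupled to $l+a$, or $0$ if there is none. A nonzero $\xi_a$ lies between $2^{-0.6\Lambda}$ and $2^{-18}$.

For a set $I''$ not containing $a$, draw a term of $G_{I''}$ with probability proportional to its value. Up to a power of two, which is $1$ for $I''=\emptyset$, the ratio $G_{I''\cup\{a\}}/G_{I''}$ is the expectation of $2^y$. Here $y$ counts the selected links $i<l$ coupled to $l+a$. Given all other choices, the odds of selecting such a link $i$ are $z^{w_i}$ times $1$, $2$, or $4$. There are at most two such links, and they are not crowded. So the expectation lies in $[1+0.9\xi_a,\,1+5\xi_a]$.

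Take $I''=\emptyset$. Since $G_\emptyset=1-r_0$, the number $H_a$ is within $2^{-0.97\Lambda}$ of this expectation. If $\xi_a=0$, then $H_a=1$, as it is a multiple of $2^{-\delta}$. If $\xi_a=z^{w_i}>0$, then
\begin{equation}\label{eqprob}
\bigl|H_a-1-\Pr[\,i\text{ is selected}\,]\bigr|\le0.01\,\xi_a\qquad\text{and}\qquad 0.9\,\xi_a\le H_a-1\le5\,\xi_a ,
\end{equation}
where the probability refers to $G_\emptyset$. In particular, $1\le H_a\le1.01$ in all cases.

Therefore \eqref{eqratio} gives $0.9\xi_b\le H_{b+1}-H_b\le6\xi_b$. Suppose $\xi_b>0$. By \eqref{eqprob}, $\xi_{b+1}$ and $\xi_b$ are then within a factor $13$. They come from the same link $i$, since that link is not crowded. But now \eqref{eqprob} gives $|H_{b+1}-H_b|\le0.02\xi_b$, a contradiction. Hence $\xi_b=0$, and one of $l,l+1,l+2$ is exact.

\medskip
\emph{Propagation.} Suppose that the admissible index $l$ is itself exact. Then $\xi_0=0$, so link $l$ is not coupled to a link of smaller index. Thus $F_{l+1}=F_l(1+z^{w_l})=1-z^{2w_l}$. So $H_1$ is a power of two in $[1,1.01]$, and $l$ is regular. Consequently, whenever $l,l+1,l+2$ are admissible, index $l+2$ is regular and is not coupled to a link of smaller index.
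\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_nf}]
By Claim~\ref{cl_reg} there are $O(K)$ coupled pairs. If two consecutive links are not coupled, the second uses $Y$ only when $Y=A/2$, and we let it read $A/2$ instead. Now dissolve all coupled links, and the first and last link of every segment, into single additions and segments of doublings. We still have $O(K)$ segments and $O(K)$ single additions, the latter with coefficients $1$ or $1/2$. Each remaining link has $w\le d+1$, so its length is at most the duration of its segment.

Each segment $\sigma$ now has one input and one output, and multiplies its input by $2^{u_\sigma}\prod(1+z^w)$, the product being over its links. Let $\mu(\alpha,\alpha')$ be the total weight of the paths from the output of $\alpha$ to the input of $\alpha'$ through single additions. The dummy segments stand for $v_0$ and $v_r$. Multiply all $\mu(0,\cdot)$ by $2^{U-n-1}$. The weights satisfy the stated bounds, the polynomial $F$ takes the form \eqref{eqF}, and $F_{J+1}=1-z^n$.

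Follow the larger summand backwards from $v_r$. Along each edge the value changes by a factor of at most $2$, whereas every segment at least doubles its input. So this path visits every segment, and $\mu(\alpha,\alpha+1)>0$.

Finally, \eqref{eqfew} and the coefficient bounds hold for the new segments as well. Hence the proof of Claim~\ref{cl_reg} applies to them, and gives the remaining assertions.
\end{proof}

\end{document}
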